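\documentclass[reqno]{amsart}
\usepackage{amssymb,a4wide}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\chart}{\mathfrak{C}}
\newcommand{\exA}{\widetilde{\mathsf A}}
\newcommand{\exD}{\widetilde{\mathsf D}}
\newcommand{\exE}{\widetilde{\mathsf E}}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}

\title[Classification of Lagrangian fillings]{Classification of Lagrangian fillings for Legendrian links of affine type $\exD$ and of surface type}
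\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the exact embedded Lagrangian fillings of the Legendrian link of affine type $\exD_n$ are classified up to Hamiltonian isotopy by the seeds of its cluster structure, and that every Hamiltonian isotopy class is weakly contractible. No assumption on orientability or Maslov class is needed. The same holds for a family of positive braid links whose cluster structures come from polygons with any number of punctures. More generally, for marked surfaces with boundary of any genus, the space of graded fillings is weakly equivalent to the discrete set of tagged triangulations.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}

An exact Lagrangian filling of the rainbow closure of a positive braid determines a toric chart in the augmentation variety, or in the moduli space of constructible sheaves. This chart is invariant under Hamiltonian isotopy \cite{EHK,STWZ}. The varieties carry cluster structures \cite{GSW}, and Lagrangian disk surgery \cite{Yau,STW} acts on the charts by cluster mutation.

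Using the $N$-graphs of Casals and Zaslow \cite{CZ}, An, Bae and Lee \cite{ABL} realized every seed by a filling for the links of affine type $\exD\exE$. Casals and Gao \cite{CG} then did so for all positive braids; see \cite{C2} for a recent account. These theorems are lower bounds on the set of fillings. Casals \cite{C1} and Casals--Gao \cite{CG} conjectured that such bounds are sharp.

An upper bound requires the construction of Hamiltonian isotopies, and here much less is available. Eliashberg and Polterovich \cite{EP} showed that the space of Lagrangian disks bounded by the standard unknot is contractible. Thomson \cite{Tho} showed that the Hopf link has exactly two fillings. C\^ot\'e and Dimitroglou Rizell \cite{CD} proved a uniqueness theorem for cotangent fibers of open surfaces. We know of no classification in the literature for a link with infinitely many fillings.

\subsection{The results}

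The main result turns the lower bound of \cite{ABL} into a classification in type $\exD$. For $m\ge2$ and $p\ge0$ with $m+3p\ge4$, let $\lambda(m,p)\subset S^3$ be the rainbow closure of the $(p+2)$-strand braid
\[
\beta(m,p)=(\sigma_2\sigma_1)(\sigma_3\sigma_2)\cdots(\sigma_{p+1}\sigma_p)\,(\sigma_p\sigma_{p+1})\cdots(\sigma_2\sigma_3)(\sigma_1\sigma_2)\,\sigma_1^{m-2}.
\]
The link $\lambda(\exD_n)$ of \cite{ABL} is $\lambda(n-2,2)$, the presentation used in \cite{CN}. There are infinitely many seeds whenever $p\ge2$.

By an \emph{exact filling} of a link in $S^3$ we mean a properly embedded Lagrangian surface in $\R^4$ that is the cone over the link near infinity, and on which the radial Liouville form has a compactly supported primitive. Hamiltonian isotopies are compactly supported.

\begin{theorem}[Theorem~\ref{thm:links}]\label{intro:links}
Let $\lambda=\lambda(\exD_n)$ with $n\geq4$, or more generally $\lambda=\lambda(m,p)$.
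\begin{enumerate}
\item Every exact filling of $\lambda$ is orientable, has Maslov class zero, and induces a cluster chart.
\item Taking the chart is a bijection from Hamiltonian isotopy classes of exact fillings to seeds.
\item Every Hamiltonian isotopy class is weakly contractible.
\end{enumerate}
\end{theorem}

We deduce this from a theorem about marked surfaces $S$ with nonempty boundary. We consider exact Lagrangians in $T^*S$ that are asymptotic to a two-strand braid along each boundary component and to the cotangent fiber at each puncture. Let $\Fill(S)$ be the space of those whose Maslov class vanishes relative to the ends; see Definition~\ref{def:filling}.

\begin{theorem}[Theorem~\ref{thm:surfaces}]\label{intro:surfaces}
Let $S$ be a marked surface as in Assumption~\ref{assumption}. The Hamiltonian isotopy classes in $\Fill(S)$ are in bijection with the tagged triangulations of $S$, and each class is weakly contractible.
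\end{theorem}

The link $\lambda(m,p)$ corresponds to the $m$-gon with $p$ punctures. An annulus gives the affine type $\exA$, with fillings in its cotangent bundle. Our proof uses that the fillings are double covers. It does not classify fillings in type $\exE$, and it does not settle the conjecture for all positive braids.

The proof starts by making a filling $L$ holomorphic for an almost complex structure $J$ whose complex lines are all \emph{Lagrangian}. Such structures are classical in the study of elliptic Monge--Amp\`ere equations \cite{Lab}. They are not tamed by the symplectic form, so there is no a priori area bound. The key point is that a variation of Lagrangian planes is described by a function, which here satisfies a maximum principle. This gives the area bound, and with it a fibration by Lagrangian planes for which $L$ is a branched double cover. Holomorphic foliations adapted to a Lagrangian surface were used in \cite{EP,HI}, where the leaves are symplectic.

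The double cover determines a $2$-graph as in \cite{TZ,CZ}, dual to a triangulation. Fillings attached to triangulations appear in \cite{STWZ}. Our flat models and our treatment of signs at punctures follow the theory of quadratic differentials in \cite{BS}. Cutting along the triangulation reduces the classification to two elementary pieces. In each of them $L$ has degree one for a second Lagrangian fibration, and is therefore a graph.

\subsection{Organization of the paper}

Section~\ref{sec:cluster} collects what we need about cluster algebras from surfaces. In Section~\ref{sec:fibration} we construct the Lagrangian fibrations and treat the two elementary pieces. In Section~\ref{sec:graphs} we prove Theorem~\ref{intro:surfaces} and compare surgeries with flips. Theorem~\ref{intro:links} is proved in Section~\ref{sec:links}.

\section{Cluster algebras}\label{sec:cluster}

\subsection{Basics on marked surfaces}

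A \emph{marked surface} is a connected Riemann surface $S$, obtained from a closed one by deleting a nonempty finite set, together with the following data: a finite set $P\subset S$ of \emph{punctures}; and for each end, an integer $m_j\ge1$ and a holomorphic coordinate $z_j$ identifying the end with $\{|z_j|>1\}$. The function
\[
\eta_j=\tfrac{2}{m_j}\re z_j^{m_j/2}
\]
is defined up to sign. Its zero set cuts the end into $m_j$ \emph{sectors}. Adding a circle at infinity to each end, with one marked point for each sector, gives a bordered surface with marked points in the sense of \cite{FST}. For $S=\C$ we speak of an $m$-gon.

\begin{assumption}\label{assumption}
Except in Section~\ref{sec:fibration}, we exclude, as in \cite{FST}, the unpunctured monogon, digon and triangle, and the once-punctured monogon.
\end{assumption}

A self-folded triangle consists of a loop enclosing one puncture and a \emph{radius} leading to that puncture. A \emph{tagged triangulation} $T$ amounts to an ideal triangulation together with a sign $\epsilon_x$ at each puncture $x$ that is not enclosed in this way; see \cite[\S9]{FST} and \cite[\S8]{BS}. If we assign signs to all punctures and flip an arc other than a radius, keeping the signs, then $T$ changes by a flip.

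For a tagged arc $e$ of $T$, let $\bar e$ be the corresponding ideal arc. For both tagged arcs of a self-folded triangle we take $\bar e$ to be the loop. The entry $b_{ef}$ of the exchange matrix $B(T)$ is the number of triangles, not self-folded, in which $\bar f$ follows $\bar e$, minus the number in which $\bar e$ follows $\bar f$. Let $\Ex(S)$ be the graph of tagged triangulations and flips.

\begin{theorem}[{\cite[Theorem~7.11 and \S9]{FST}}]\label{thm:FST}
The graph $\Ex(S)$ is connected. It is the exchange graph of any cluster algebra with exchange matrix $B(T)$, and the seed at a vertex $T'$ has matrix $B(T')$. Its fundamental group is normally generated by cycles of length $4$ and $5$.
\end{theorem}

\subsection{Combinatorics of exchange graphs}

\begin{lemma}\label{lem:cover}
Let $\varphi\colon\Ex(S)\to\Ex(S)$ be a covering of graphs that preserves $|b_{ef}|$ for every pair of edges $e,f$ at a common vertex. Then $\varphi$ is an isomorphism.
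\end{lemma}

\begin{proof}
Let $T_e$ and $T_f$ be the flips of $T$ that replace $e$ by $e^*$ and $f$ by $f^*$. They differ in two arcs, so there are no cycles of length at most $3$. Consider a path of length at most $3$ from $T_e$ to $T_f$, and suppose that it removes an arc $g\in T\setminus\{e,f\}$. Then it removes exactly $e^*,f,g$ and inserts exactly $e,f^*,g$. Either the first flip removes $g$ or the last inserts $g$, and by symmetry we may assume the former. The first flip then inserts $e$ or $f^*$ while $e^*$ and $f$ are present, which is impossible.

Thus a cycle of length at most $5$ through the edges $e,f$ lies in the rank two exchange graph that they generate. So it exists if and only if $|b_{ef}|\le1$, and it is then unique.

Now let $Z$ be a cycle of length $4$ or $5$ through $\varphi(T)$. The lifts at $T$ of its two edges lie on a cycle $Z'$ of length $4$ or $5$. The closed walk $\varphi(Z')$ has no backtracking, so it is a cycle, and it equals $Z$ by uniqueness. Hence all lifts of $Z$ are closed, and Theorem~\ref{thm:FST} shows that $\varphi$ has degree one.
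\end{proof}

\section{Lagrangian fillings and Lagrangian fibrations}\label{sec:fibration}

\subsection{Fillings}

Let $\pi\colon X=T^*S\to S$ be the projection, $\theta$ the canonical form, and $\omega=d\theta$. Fix a holomorphic immersion $z\colon S\to\C$, which exists by \cite{GN}; for $S=\C$ take the identity. Then $X=S\times\C$ with $\theta=\re(w\,dz)$. Write $dw\wedge dz=\omega+i\rho_0$, and let $\kappa_0$ be the flat K\"ahler form.

A Lagrangian plane with unit bivector $\xi$ has an \emph{angle} $\alpha$, defined by $\kappa_0(\xi)=\cos\alpha$ and $\rho_0(\xi)=\sin\alpha$. For an unoriented plane it is defined modulo $\pi$. Complex lines have angle $0$. The graph of $dh$ has angle
\begin{equation}\label{eq:angle}
\arctan\lambda_1+\arctan\lambda_2,
\end{equation}
where $\lambda_1,\lambda_2$ are the eigenvalues of the Hessian of $h$.

\begin{definition}\label{def:filling}
A \emph{weak filling} is a properly embedded Lagrangian surface $L\subset X$ without closed components, with a primitive $h$ of $\theta|_L$, which satisfies the following conditions. Outside a compact set, for some $R$, it consists of
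\begin{itemize}
\item[(H)] the \emph{horizontal ends}, which are the graphs of $\pm d\eta_j$ over $\{|z_j|>R\}$, with $h=\pm\eta_j$; and
\item[(V)] for each $x\in P$, a \emph{vertical end} $\{z=z(x)+g(w),\ |w|>R\}$ over a coordinate disk about $x$, where $|g|+|w||dg|\to0$ as $w\to\infty$.
\end{itemize}
Moreover, $L$ is \emph{graded}:
\begin{itemize}
\item[(G)] its angle has a lift $\alpha\colon L\to\R$ that tends to $0$ at infinity.
\end{itemize}
We say that $L$ is \emph{holomorphic at infinity} if each $g$ is holomorphic. It is a \emph{filling} if $g=0$ and $h=0$ on each vertical end. The spaces of fillings and weak fillings are $\Fill(S)\subset\Fill'(S)$.
\end{definition}

A \emph{family} is smooth and parametrized by a compact manifold, and the compact set, the constant $R$ and the limit in (V) are uniform in the parameter. Homotopy groups are defined using such families. Condition (G) persists along any path of surfaces satisfying the other conditions. A path of fillings has a compactly supported generating function, so the components of $\Fill(S)$ are the Hamiltonian isotopy classes.

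\begin{lemma}\label{lem:cutoff}
The inclusion $\Fill(S)\subset\Fill'(S)$ is a weak equivalence. A weak filling that is holomorphic at infinity is joined to a filling through such weak fillings.
\end{lemma}

\begin{proof}
On a vertical end put $Q=\re(gw)-h$. Then $dQ=\re(g\,dw)$, so the function $Q(w)$ determines both $g$ and $h$, and $Q=o(|w|)$. Let $\chi$ vanish on $[0,1]$ and equal $1$ on $[2,\infty)$. Given a family, replace $Q$ by $(1-t\chi(|w|/R'))Q$ for $t\in[0,1]$. On the modified part, $|g|+|w||dg|$ tends to $0$ uniformly as $R'\to\infty$. For large $R'$ we therefore get a homotopy of weak fillings that ends in $\Fill(S)$. It fixes any given subfamily of fillings, and it preserves holomorphicity at infinity.
\end{proof}

\subsection{Adapted almost complex structures}

Let $\nu=(\nu_1,\nu_2,\nu_3)$ be the standard basis of anti-self-dual forms, normalized by $\nu_i^2=-\omega^2$. For a unit simple bivector $\xi$ we have $|\nu(\xi)|=1$. Put $\cJ=C_c^\infty(X,\R\times\R^3)$. To $(\vartheta,y)\in\cJ$ we attach the forms
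\[
\rho=\sqrt{1+|y|^2}\,(\cos\vartheta\,\rho_0-\sin\vartheta\,\kappa_0)+y\cdot\nu,\qquad\Omega=\omega+i\rho.
\]
Pointwise, these are all the solutions of $\rho\wedge\omega=0$ and $\rho^2=\omega^2$. Since $\Omega^2=0$ and $\Omega\wedge\bar\Omega>0$, there is a unique almost complex structure $J$ for which $\Omega$ has type $(2,0)$. A real $2$-plane is $J$-complex exactly when $\Omega$ vanishes on it. In particular, $J$-holomorphic curves are Lagrangian. We write $J\in\cJ$, and we denote by $J^t$ the structure given by $(t\vartheta,ty)$. We call $J$ \emph{adapted} to $L$ if $L$ is $J$-holomorphic.

\begin{lemma}\label{lem:adapted}
A family of weak fillings that are holomorphic at infinity admits a family of adapted structures in $\cJ$. For each member, the set of adapted structures is path connected.
\end{lemma}

\begin{proof}
The lift $\alpha$ has compact support and orients $L$. The structure $J$ is adapted if and only if $\sin(\vartheta-\alpha)=y\cdot\nu(\xi)/\sqrt{1+|y|^2}$ along $L$. The right side lies in $(-1,1)$, and $\vartheta-\alpha$ vanishes at infinity. So the condition is equivalent to
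\begin{equation}\label{eq:adapted}
\vartheta|_L=\alpha+\arcsin\frac{y\cdot\nu(\xi)}{\sqrt{1+|y|^2}}.
\end{equation}
Thus $y$ is arbitrary, and $\vartheta$ is any compactly supported extension of a prescribed compactly supported function on $L$. Both claims follow.
\end{proof}

\subsection{Lagrangian fibrations}

Every $J\in\cJ$ extends to $\bar X=S\times\CP^1$. The class $A$ of $\{\mathrm{pt}\}\times\CP^1$ generates $H_2(\bar X)$, and satisfies $A\cdot A=0$ and $c_1(A)=2$. A \emph{$J$-fiber} is a $J$-holomorphic sphere in the class $A$. We use the following standard facts, none of which needs a taming form.

By positivity of intersections and adjunction \cite[Appendix~E]{MS}, $J$-fibers are embedded and pairwise disjoint. By \cite{HLS}, an embedded holomorphic sphere with trivial normal bundle is regular, and its deformations foliate a neighborhood of it. Finally, holomorphic spheres in a compact set with bounded area for a Hermitian metric subconverge to a cusp curve \cite[\S1.5]{Gro}.

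\begin{proposition}\label{prop:fibration}
For every $J\in\cJ$, the $J$-fibers are the fibers of a smooth fibration $\pi_J\colon\bar X\to S$ with $\pi_J(x,\infty)=x$. It varies smoothly in smooth families of $J$, and continuously in $C^\infty$-continuous families, provided that the supports are uniformly compact.
\end{proposition}

\begin{proof}
Choose a compact $K\subset S$ and $R>0$ such that $(\vartheta,y)$ is supported in $K\times\{|w|<R\}$. Let $U$ be the set of $x\in S$ such that a $J$-fiber passes through $(x,\infty)$. It is open and contains $S\setminus K$. To prove $U=S$, we take a smooth path $x\colon[0,1]\to S$ with $x([0,1))\subset U$ and show that $x(1)\in U$. Enlarge $K$ to contain the path.

For $t<1$, let $F_t\subset X$ be the plane obtained from the $J$-fiber through $(x(t),\infty)$ by removing that point. It avoids the standard fibers over $S\setminus K$, so it lies over $K$. The sphere meets each $S\times\{w\}$ with $R\le|w|\le\infty$ once and transversely. Over this range it is therefore a graph, on which $z=\zeta_t(w)$ is holomorphic and uniformly bounded. By the Cauchy estimates, its part in $\{2R\le|w|\le\infty\}$ has uniformly bounded area. It remains to bound the area of the rest. Fix a $J$-Hermitian metric on $\bar X$ with fundamental form $\kappa$. Below, $C$ denotes constants independent of $t$.

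\smallskip\noindent\emph{Step 1: the variation.}
Let $V$ be the normal velocity of $F_t$. The form $\sigma=\iota_V\Omega|_{F_t}$ has type $(1,0)$, and $|\sigma|$ is comparable to $|V|$ on $\{|w|\le4R\}$. Differentiating $\Omega|_{F_t}=0$ gives $d\sigma=-i\,\iota_Vd\rho$ on $F_t$. Hence $\re\sigma$ is closed. As $F_t$ is a plane, $\sigma=df+i*df$ for a real function $f$, and
\begin{equation}\label{eq:elliptic}
|V|\le C|df|,\qquad|\Delta f|\le C|df|\qquad\text{on }F_t\cap\{|w|\le4R\}.
\end{equation}
In particular, $f$ satisfies the maximum and minimum principles.

\smallskip\noindent\emph{Step 2: a bound for $f$.}
For $|w|\ge R$ we have $df=-\re(\dot\zeta_t\,dw)$. Put $v=\dot\zeta_t(\infty)=\frac d{dt}z(x(t))$, which is bounded. Then
\[
f=-\re(vw)+\mathrm{const}\cdot\log|w|+f_0,
\]
where $f_0$ is harmonic on $\{R\le|w|\le\infty\}$. Write $\osc_r$ for the oscillation over $|w|=r$. The maximum principle gives $\osc_Rf\le\osc_{4R}f$, and the Poisson formula gives $\osc_{4R}f_0\le\frac12\osc_Rf_0$. Therefore
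\[
\osc_{4R}f\le8R|v|+\tfrac12\bigl(\osc_Rf+2R|v|\bigr)\le9R|v|+\tfrac12\osc_{4R}f.
\]
After adding a constant to $f$, we have $|f|\le18R|v|\le C$ on all of $F_t\cap\{|w|\le4R\}$.

\smallskip\noindent\emph{Step 3: a bound for the area.}
Let $\chi(|w|)\geq0$ equal $1$ for $|w|\le2R$ and $0$ for $|w|\ge3R$. Put $E(t)=\int_{F_t}\chi^2\kappa$ and $I=\int_{F_t}\chi|df|$. The area of $F_t\cap\{|w|\le3R\}$ is at most $E+C$. Integration by parts, \eqref{eq:elliptic} and Step 2 give
\[
\int\chi^2|df|^2=-\int f\bigl(2\chi\langle d\chi,df\rangle+\chi^2\Delta f\bigr)\le CI.
\]
By Cauchy--Schwarz, $I^2\le(E+C)\,CI$. Consequently
\[
|E'(t)|=\Bigl|\int_{F_t}\iota_Vd(\chi^2\kappa)\Bigr|\le CI\le C(E+1),
\]
and $E$ is bounded on $[0,1)$.

\smallskip
As $t\to1$, the spheres subconverge to a cusp curve through $(x(1),\infty)$. No component lies in the open surface $S\times\{\infty\}$. So the intersection numbers of the components with that surface are nonnegative, and their sum is $1$. The component through $(x(1),\infty)$ therefore has class $A$. This proves $U=S$.

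The $J$-fibers foliate an open subset of $\bar X$. This subset is also closed, since the fibers labeled by $K$ form a compact family and the others are standard. Hence it is all of $\bar X$. The dependence on $J$ follows from regularity and the implicit function theorem.
\end{proof}

Near $S\times\{\infty\}$ we use the local coordinates $a=z\circ\pi_J$ and $u=1/w$. In the next statement, ``smooth'' means smooth in $(a,u)$ up to $u=0$.

\begin{proposition}\label{prop:straight}
For $J\in\cJ$ there are a symplectomorphism $\Phi_J$ of $X$ and a function $G$, depending on $J$ as in Proposition~\ref{prop:fibration}, with $\pi\circ\Phi_J=\pi_J$ and $\Phi_J^*\theta=\theta-dG$. Over any open subset of $S$ whose cotangent fibers are $J$-holomorphic, $\Phi_J$ is the identity and $G=0$. Near $u=0$ we have
\begin{equation}\label{eq:asymp}
z=a+b(a)u+O(u^2),\qquad G=b(a)\log|u|+\mathrm{smooth},\qquad w'=u^{-1}-2\partial_ab\,\log|u|+\mathrm{smooth},
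\end{equation}
where $w'=w\circ\Phi_J$ and $b$ is a smooth real function.
\end{proposition}

\begin{proof}
The function $z$ is smooth in $(a,u)$ and holomorphic in $u$, which gives the first expansion with some complex $b$. On a fiber, $\theta=\re(u^{-1}\partial_uz\,du)$. This form is exact because the fiber is a Lagrangian plane, so $b$ is real. Let $G$ be the fiberwise primitive of $\theta$ such that $G-b\log|u|$ vanishes at $u=0$.

The form $\theta-dG$ vanishes on the fibers of $\pi_J$. Hence it equals $\Phi_J^*\theta$ for a unique map $\Phi_J\colon X\to T^*S$ covering $\pi_J$. Near $u=0$ it equals $\re(u^{-1}da)-\log|u|\,db$ plus a smooth form, which gives the last expansion. Since $\Phi_J^*\omega=\omega$, the map $\Phi_J$ is a local diffeomorphism. By the expansion it is proper on each fiber. A proper local diffeomorphism between planes is a diffeomorphism. The remaining claims follow from the construction.
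\end{proof}

Suppose that $L$ is holomorphic at infinity. On a vertical end, $a$ is a smooth function of $u$, and \eqref{eq:asymp} shows that the derivative of $w\mapsto w'$ tends to the identity. So the image of the end under $\Phi_J$ satisfies (V), with $g=O(|w'|^{-1})$ and $dg=O(|w'|^{-2})$. Thus $\Phi_{J^t}(L)$ is a path of weak fillings from $L$ to
\[
L_J:=\Phi_J(L),
\]
whose primitive is $h'=h-G$. The same holds in families.

\subsection{The triangle and the once-punctured monogon}

\begin{proposition}\label{prop:pieces}
Let $S=\C$, with either $m=3$ and $P=\emptyset$, or $m=1$ and $P=\{0\}$. Then $\Fill(S)$ and $\Fill'(S)$ are weakly contractible.
\end{proposition}

The first case is essentially the theorem of \cite{EP}.

\begin{proof}
The horizontal end is $w^2=z^{m-2}$. Pass to the coordinates $(Z,W)=(w,-z)$. This preserves $\omega$, $\rho_0$ and $\kappa_0$, and $\re(W\,dZ)$ has the primitive $h-\re(zw)$ on $L$. For $m=3$, put $U=\C$ and $\varphi_0=-\frac13\re Z^3$. For $m=1$, put $U=\C^*$, and let $\varphi_0$ equal $\re Z^{-1}$ near $0$ and vanish near infinity. Then the graph of $d\varphi_0$ over $U$ is a filling. Every filling agrees with it, together with its primitive, outside a compact set.

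Take a family of fillings $L$ with adapted structures $J$, and apply Propositions~\ref{prop:fibration} and~\ref{prop:straight} to the projection $Z$. The closure of $L$ in $\C\times\CP^1$ is a properly embedded $J$-holomorphic curve. It meets the fibers over large $Z$ once, so it meets every $J$-fiber once and transversely. The intersection lies at $W=\infty$ only when $m=1$ and the fiber is the one over $0$. Hence $\Phi_J(L)$ is the graph of an exact form $d\varphi$ over $U$, with $\varphi=\varphi_0$ for large $Z$. Follow the homotopy $\Phi_{J^t}(L)$ by the linear homotopy from $\varphi$ to $\varphi_0$. For $m=3$ this contracts the family through fillings.

For $m=1$ the homotopy perturbs the end $W=-Z^{-2}$. On that end $u=-Z^2$, so \eqref{eq:asymp} gives $a=Z+O(|Z|^2)$ and $W'=-a^{-2}+O(|a|^{-1})$. At every stage the end is therefore the graph of $d(\varphi_0+\psi)$ over a punctured disk, with $d\psi=O(|a|^{-1})$ and $\psi=O(|\log|a||)$ uniformly. Multiply $\psi$ by a cutoff that vanishes for $|a|\le\varepsilon$ and equals $1$ for $|a|\ge2\varepsilon$. For small $\varepsilon$, the modified part lies in $\{|W|\ge\frac18\varepsilon^{-2}\}$, so it misses the rest of the surface. We obtain a homotopy through fillings with the same endpoints. Lemma~\ref{lem:cutoff} gives the claim for $\Fill'(S)$.
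\end{proof}

\section{\texorpdfstring{$2$}{2}-graphs and tagged triangulations}\label{sec:graphs}

\subsection{The \texorpdfstring{$2$}{2}-graph of a filling}

Let $L$ be a weak filling that is holomorphic at infinity, and let $J$ be adapted to it. The closure $\bar L\subset\bar X$ is an embedded $J$-holomorphic curve with intersection number $2$ with the $J$-fibers. No component is a $J$-fiber, since it would meet the rest of $\bar L$. Thus $\pi_J\colon\bar L\to S$ is a branched double cover with finitely many branch values.

Away from $P$ and the branch values, $L_J$ is locally the union of the graphs of $dh_1$ and $dh_2$, where $h_1,h_2$ are the two branches of $h'$. Since $L_J$ is embedded, $d(h_1-h_2)\ne0$. We now describe the remaining points.

\smallskip\noindent(a) \emph{A branch point in $X$.} The local intersection number with the $J$-fiber is $2$. By the local form of such intersections \cite[Appendix~E]{MS}, we have $a=s^2+O(|s|^3)$ for a coordinate $s$ on $L$, after an affine change of the coordinate $a$. Since $L_J$ is tangent to the fiber, the dual coordinate is $w'=w'_0+M(s)+O(|s|^2)$ with $M$ real linear and invertible. The leading term of $\re(dw'\wedge da)=0$ forces $M(s)=\gamma s$ with $\gamma\in\C^*$. In the $C^1$ coordinate $v=\sqrt a$ we obtain
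\[
d(h_1-h_2)=4\re(\gamma v^2dv)+O(|v|^3).
\]
So the zero set of $h_1-h_2$ in $S$ has three prongs at the branch value.

\smallskip
At a puncture $x$, normalize $z(x)=0$ and put $r=|a|$. On the vertical end write $g=g_1u+O(u^2)$. By exactness $g_1$ is real, and $h-g_1\log|u|$ is smooth. Put $c_x=g_1-b(x)\in\R$. By \eqref{eq:asymp},
\[
a=c_xu+O(|u|^2),\qquad h'=(g_1-b(a))\log|u|+\mathrm{smooth}.
\]

\noindent(b) \emph{A puncture with $c_x\ne0$}, which we call a \emph{pole}. The cover is unbranched over $x$. One branch $h_2$ is smooth, and the other is
\[
h_1=c_x\log r+e,\qquad e=O(1),\quad de=O(|\log r|),\quad\nabla^2e=O(r^{-1}).
\]

\noindent(c) \emph{A puncture with $c_x=0$.} The curve $\bar L$ is tangent to the $J$-fiber at $(x,\infty)$, necessarily with multiplicity $2$. Hence $a=c'u^2+O(|u|^3)$ with $c'\ne0$, and $dh'=\re(w'da)=2\re(c'du)+o(1)$. So $h'$ is of class $C^1$ at this branch point, with nonzero differential. The zero set of $h_1-h_2$ in $S$ has one prong at $x$.

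\smallskip
The function $\delta=|h_1-h_2|$ is thus a continuous map $S\to[0,\infty]$, infinite exactly at the poles. Its zero set $\Gamma$ is a graph with a trivalent vertex at each point (a), a univalent vertex at each point (c), and $m_j$ unbounded edges in the $j$th end.

\begin{lemma}\label{lem:graph}
Each component of $S\setminus\Gamma$ is either a disk containing exactly one pole, or an unpunctured disk containing exactly one sector near infinity. The graph $\Gamma$ is connected and is dual to a decomposition of $S$ into ideal triangles and once-punctured monogons.
\end{lemma}

\begin{proof}
Choose a \emph{transverse line field}. By this we mean a line field on the complement of $P$ and the vertices that is transverse to $\ker d(h_1-h_2)$, radial near the poles, and tangent to the curves $\im z_j^{m_j/2}=\mathrm{const}$ near infinity. While $\delta$ stays in a compact subinterval of $(0,\infty)$, a leaf cannot approach $\Gamma$, a pole, or infinity. So $\delta$ maps each leaf in $S\setminus\Gamma$ bijectively onto $(0,\infty)$.

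A component of $S\setminus\Gamma$, with its poles removed, is therefore the product of $(0,\infty)$ with any of its level sets, and these are connected. For large $s$, the set $\delta^{-1}(s)$ consists of one circle around each pole and one line in each sector. This proves the first claim.

The leaves also retract the complement of the poles onto the neighborhoods $\{\delta\le s\}$ of $\Gamma$, so $\Gamma$ is connected. It is not a single line, since $S$ is not an unpunctured digon. Now take the leaf through one interior point of each edge. It joins two marked points, and it is parallel to a boundary segment if the edge is unbounded. These leaves cut out a triangle around each trivalent vertex and a once-punctured monogon around each univalent vertex.
\end{proof}

Add a radius to each monogon, and put $\epsilon_x=\operatorname{sign}c_x$ at the punctures not enclosed in self-folded triangles. This defines a tagged triangulation $T(L,J)$. An enclosed puncture is either a univalent vertex or a pole surrounded by a loop edge of $\Gamma$.

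For a tagged arc $e$, let $\gamma_e\in H_1(\bar L)$ be the class of the preimage of the edge dual to $\bar e$. We orient it as boundary of the region where $h'$ is the larger of the two branches. The curves over two distinct edges meet only over common trivalent vertices. By (a), the three curves through such a point are tangent to three oriented lines that are permuted by the rotation through $2\pi/3$. Hence
\begin{equation}\label{eq:intersection}
|\gamma_e\cdot\gamma_f|=|b_{ef}|.
\end{equation}

\begin{lemma}\label{lem:constant}
The triangulation $T(L,J)$ and the classes $\gamma_e$ are locally constant in families of pairs $(L,J)$. In particular, $T(L)=T(L,J)$ is independent of $J$ and is a Hamiltonian isotopy invariant.
\end{lemma}

\begin{proof}
Around each vertex of $\Gamma$ choose a small disk whose boundary meets $\Gamma$ transversely in three points or in one point. Perturb $(L,J)$ slightly. Outside the disks $\Gamma$ moves by an isotopy, and the nonzero numbers $c_x$ keep their signs. The preimage of each disk in $\bar L$ is still a disk, so it contains exactly one branch point by the Riemann--Hurwitz formula. By Lemma~\ref{lem:graph}, $\Gamma$ is connected, and every cycle of $\Gamma$ inside a disk surrounds a pole.

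It follows that a tripod remains a tripod. At a univalent vertex $x$, the perturbed graph has a single leg. It ends either at $x$, or at a trivalent vertex carrying a loop around $x$. Both cases give the same self-folded triangle. The curves $\gamma_e$ change only by an isotopy and by modifications inside disks of $\bar L$. The last claim follows from Lemma~\ref{lem:adapted}.
\end{proof}

\subsection{Fillings from triangulations}

Let $T$ be a tagged triangulation. Write $P=P_0\sqcup P_1$, where $P_0$ consists of the enclosed punctures. Let $\cA$ be the system of arcs other than the radii. It cuts $S$ into triangles and once-punctured monogons. We model these on
\[
\Delta_m=\{z\in\C:|\im z^{m/2}|\le1\},\qquad m=3\text{ or }1,
\]
with the flat metric $|z|^{m-2}|dz|^2$ and the two-valued function $\pm\eta=\pm\frac2m\re z^{m/2}$. Each of the $m$ sides is a line on which $\eta$ is an arc length parameter.

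Glue the models along $\cA$ by isometries matching the zeros of $\eta$, and attach a Euclidean half-plane along each boundary segment. The function $\pm\eta$ extends to the glued surface and has no critical points away from the cone points. The set $\{\eta\neq0\}$ consists of a half-cylinder for each point of $P_1$ and a half-plane for each sector. Reparametrizing these along the level lines, we identify the glued surface with $S\setminus P_1$ by an orientation-preserving diffeomorphism such that:
\begin{itemize}
\item the gluing lines represent $\cA$, and the centers of the monogons go to $P_0$;
\item the diffeomorphism is holomorphic near the cone points;
\item $\eta=\pm\eta_j$ near infinity and $2|\eta|=-\log r$ near $P_1$, and the gluing lines are orthogonal to the level sets in these regions.
\end{itemize}
Let $\ell$ be a function on $S\setminus P_1$ that is supported near $P_1$ and equals $\frac12\epsilon_x\log r$ near $x\in P_1$. Define $L_T$ as the closure of the graph of $d(\ell\pm\eta)$, with primitive $h=\ell\pm\eta$.

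\begin{lemma}\label{lem:model}
The surface $L_T$ is a weak filling, holomorphic at infinity, and $T(L_T)=T$.
\end{lemma}

\begin{proof}
Near $x\in P_1$ the branches are $\epsilon_x\log r$ and $0$. Near a cone point, $L_T$ is the complex curve $w^2=z^{m-2}$ in a holomorphic chart. So $L_T$ is smooth and embedded, and it has the required ends. The function \eqref{eq:angle} vanishes near the branch points and near infinity, which gives (G).

The function $-\Delta h$ on $L_T$, where $\Delta$ is the flat Laplacian of the base, has compact support away from the branch points. Extend it to $\varphi\in C_c^\infty(X)$. The form $\rho=\rho_0+\varphi\,\frac i2dz\wedge d\bar z$ comes from an element $J\in\cJ$, with $\vartheta=-\arctan(\varphi/2)$. It vanishes on $L_T$ and on all cotangent fibers. Thus $J$ is adapted, $\Phi_J$ is the identity, $\Gamma=\{\eta=0\}$, and $c_x=\epsilon_x$ on $P_1$.
\end{proof}

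\subsection{Classification of fillings}

\begin{theorem}\label{thm:surfaces}
The map $L\mapsto T(L)$ is a bijection from the components of $\Fill(S)$ to the tagged triangulations of $S$, and every component is weakly contractible.
\end{theorem}

The substance of the theorem lies in the next statement.

\begin{proposition}\label{prop:contract}
Let $L_k$ be a family of fillings with $T(L_k)=T$ for all $k$. Then the family is homotopic through weak fillings to the constant family $L_T$.
\end{proposition}

\begin{proof}
Choose adapted structures $J_k$, and use $\Phi_{J_k^t}$ to replace $L_k$ by $(L_k)_{J_k}$. We keep the notation $L_k$ for the result of each step.

\smallskip\noindent\emph{Step 1: the punctures in $P_1$.}
Each $x\in P_1$ is a pole of sign $\epsilon_x$ for all $k$. By (b), the quantity $\epsilon_xr\partial_r(h_1-h_2)$ has a uniform positive lower bound on a small punctured disk about $x$. Choose a cutoff $\chi(r)$, supported in this disk and equal to $1$ near $r=0$, with $|r\chi'(r)\log r|$ very small. This is possible because $\int_0dr/(r|\log r|)$ diverges. Deform the branches by
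\[
(1-t\chi)\,(h_1,h_2)+t\chi\,(\epsilon_x\log r,0).
\]
The radial derivative of their difference remains nonzero, so the surfaces stay embedded. Near $r=0$ the first branch is $c\log r+(1-t)e$ with $c\ne0$, so its graph satisfies (V) by (b). The graphs $\Gamma_k$ do not change. After this step, $L_k=L_T$ over a neighborhood of $P_1$.

\smallskip\noindent\emph{Step 2: the position of the arcs.}
Choose a family of transverse line fields, imposing no condition at $P_0$. Choose also a family of points, one on each bounded edge of $\Gamma_k$ that is not a loop. Both choices are possible locally in $k$ and can be patched by convexity. The leaves through these points form a family of arc systems $\cA_k$ isotopic to $\cA$. Along each of these arcs, $h_1-h_2$ has nonzero derivative.

For large $s$, let $N$ be the part of $\{\delta\ge s\}$ near $P_1$ and in the sectors. It is the same for all $L_k$ and for $L_T$. Moreover $N\setminus P_1=\partial N\times[s,\infty)$, and all our arcs are product lines there. Let $S_0$ be the closure of $S\setminus N$ with $P_0$ removed.

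The space of arc systems in $S_0$ isotopic to $\cA\cap S_0$, with endpoints free to slide along $\partial N$, is weakly contractible. Indeed, with fixed endpoints the components are contractible, by Gramain's theorem \cite{Gra} applied one arc at a time. The relevant configuration space of endpoints is homotopy equivalent to the torus $(S^1)^{P_1}$. Its fundamental group acts on these components by boundary Dehn twists, and this action is free.

Isotopy extension now gives a family of compactly supported isotopies of $S_0$ carrying $\cA_k$ to $\cA$. We take them of product form near $\partial N$ and extend them as products over $N\setminus P_1$. Over $N$ both branches depend only on $\delta$, so the cotangent lifts leave $L_k$ unchanged there. Thus we may assume $\cA_k=\cA$.

\smallskip\noindent\emph{Step 3: the filling near the arcs.}
Near an arc of $\cA$ take coordinates $(s_1,s_2)$ in which the arc is $\{s_2=0\}$. Label the branches $h_i$ of $L_k$ and $h_i^T$ of $L_T$ so that $\partial_{s_1}(h_1-h_2)>0$ and $\partial_{s_1}(h_1^T-h_2^T)>0$. Then $h_i=h_i^T$ near both ends of the arc. With a narrow cutoff $\chi(s_2)$, deform $h_i$ by $(1-t\chi)h_i+t\chi h_i^T$. Since $\chi$ is independent of $s_1$, the inequality persists and the surfaces stay embedded.

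Now $L_k$ and $L_T$ agree, with their primitives, except over a compact subset of $S\setminus(\cA\cup P_1)$.

\smallskip\noindent\emph{Step 4: the pieces.}
A component $U$ of $S\setminus(\cA\cup P_1)$ is the interior of some $\Delta_m$, possibly with half-planes attached. Stretching along the level lines of $\eta$ gives a diffeomorphism $U\to\C$ that preserves $\pm\eta$ and is the identity near the cone point. Subtract $d\ell$ and apply the cotangent lift. The parts of $L_k$ and $L_T$ over $U$ then satisfy (H) and (V) for the triangle or for the once-punctured monogon.

They also satisfy (G). Each part is a disk, or an annulus with one horizontal end, so its angle has a lift that vanishes on the horizontal end. Off the branch point this lift equals \eqref{eq:angle}, by connectedness. Along a vertical end, (b) and (c) show that the two eigenvalues of the Hessian tend to $+\infty$ and $-\infty$. So the lift tends to $0$ there.

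By Proposition~\ref{prop:pieces}, the family over $U$ is homotopic to $L_T$ through weak fillings. The homotopy is supported over a compact subset of $U$, so it extends to $S$. Doing this for every $U$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
The map is well defined by Lemma~\ref{lem:constant}. It is surjective by Lemmas~\ref{lem:model}, \ref{lem:cutoff} and~\ref{lem:constant}. By Proposition~\ref{prop:contract} and Lemma~\ref{lem:cutoff}, any family over a sphere $S^d$ with constant $T$ extends over the ball. The case $d=0$ gives injectivity, and the cases $d\ge1$ give weak contractibility.
\end{proof}

\subsection{Surgeries and flips}

We recall the local model of surgery along a Lagrangian disk $D$ attached to $L$; see \cite{Yau,STW}. In $\C^2$ with $\omega=\re(dz_2\wedge dz_1)$, reduce the hypersurface $\{\im z_1z_2=0\}$ by the circle action of weights $(1,-1)$. The quotient is a plane with a marked origin. Near $D$, the surface $L$ is the preimage of a curve, and $D$ is the preimage of a segment joining this curve to the origin. The surgery pushes the curve across the origin, sweeping out zero net area.

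This gives a path $L^\tau$, $\tau\in[-1,1]$, from the surgered surface $L^{-1}=L'$ to $L^1=L$. It is fixed outside a compact set, and $L^\tau$ is exact and embedded for $\tau\ne0$. For small $|\tau|$ we have $L^\tau=\{z_1z_2=\tau\}$ in a Darboux ball $B$, and $\partial D$ becomes the core of this neck. Away from the origin the path is $C^\infty$-continuous. The primitive takes the same value on both branches of $L^0$ at the double point.

\begin{proposition}\label{prop:flip}
Let $L'$ be obtained from a filling $L$ by surgery along $D$. Then $L'$ is a filling. If it is not Hamiltonian isotopic to $L$, then $T(L')$ is the flip of $T(L)$ at a tagged arc $e$ with $[\partial D]=\pm\gamma_e$ in $H_1(\bar L)$.
\end{proposition}

\begin{proof}
On $B$ write $\pm\im(dz_2\wedge dz_1)$ in terms of $(\vartheta,y)$. Changing the sign replaces $(\vartheta,y)$ by $(\vartheta+\pi,-y)$. Since the neck is connected, we may choose the sign and the lift $\vartheta$ so that \eqref{eq:adapted} holds on $L^\tau\cap B$ for one small $\tau>0$. Continue the lift $\alpha$ in $\tau$ outside a smaller ball. By continuity, \eqref{eq:adapted} holds near $\partial B$ for all small $\tau$. As in Lemma~\ref{lem:adapted}, we extend $(\vartheta,y)$ from $B$ to a continuous family $J_\tau\in\cJ$ adapted to $L^\tau$. In particular, $L^\tau$ satisfies (G) for $\tau<0$ too.

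No component of $\bar L^0$ is a $J_0$-fiber, since it would have intersection number $2$ with the rest. The double point therefore uses up the intersection number with its $J_0$-fiber. So both branches are transverse to that fiber, and its label $q\in S$ is not a puncture. At $q$, the function $h_1-h_2$ has a nondegenerate critical point with value $0$. It is a saddle, because the branches intersect positively. Choose a small disk about $q$ whose boundary meets the zero set transversely in four points.

For small $\tau\ne0$, the preimage of this disk is an annulus in the neck, so it contains two branch points. Inside the disk, $\Gamma$ has four legs, two trivalent vertices, and no cycle by Lemma~\ref{lem:graph}. Hence it is one of the two planar trivalent trees with four legs. The preimage of its middle edge is the core of the annulus. Outside the disk, the argument of Lemma~\ref{lem:constant} shows that the triangles and the signs do not change as $\tau$ crosses $0$. If the trees for $\tau>0$ and $\tau<0$ agree, then $L'$ is isotopic to $L$ by Theorem~\ref{thm:surfaces}. Otherwise the triangulations differ by the flip of the arc dual to the middle edge.
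\end{proof}

\section{Legendrian links of type \texorpdfstring{$\exD$}{affine D} and punctured polygons}\label{sec:links}

In this section $S=\C$ is the $m$-gon with $p$ punctures, where $m\ge2$ and $m+3p\ge4$.

\subsection{The links \texorpdfstring{$\lambda(m,p)$}{lambda(m,p)}}

In \cite{ABL}, the link $\lambda(\exD_n)$ is the rainbow closure of $\sigma_3\sigma_2^2\sigma_3\sigma_2^{n-4}\sigma_1\sigma_2^2\sigma_1$. Move the last two letters to the front and use $\sigma_2^{n-4}\sigma_1\sigma_2=\sigma_1\sigma_2\sigma_1^{n-4}$. The result is $\beta(n-2,2)$. Both operations are Legendrian isotopies of the closure, so $\lambda(\exD_n)=\lambda(n-2,2)$.

The initial quiver of a positive braid is its brick quiver \cite{GSW}. The vertices in row $j$ are the intervals between consecutive letters $\sigma_j$. Consecutive intervals in a row are joined by an arrow to the right. Interleaved intervals in adjacent rows are joined by an arrow to the left.

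\begin{lemma}\label{lem:quiver}
The brick quiver of $\beta(m,p)$ is the quiver of a triangulation of $S$.
\end{lemma}

\begin{proof}
For $p=0$, take a fan triangulation. Let $p\ge1$. Row $j$ has three intervals $l_j,c_j,r_j$ for $2\le j\le p$. Row $p+1$ has one, which we call both $l_{p+1}$ and $r_{p+1}$. Row $1$ has $m-1$ intervals $c_1,r_1,\dots$. The arrows are those along row $1$ from $r_1$ onward, together with the cycles
\[
l_j\to c_j\to l_{j+1}\to l_j,\qquad c_j\to r_j\to r_{j+1}\to c_j\qquad(1\le j\le p).
\]
Here we delete $l_1$, we delete $r_1$ if $m=2$, and we cancel the resulting $2$-cycle at $c_p$.

Take a digon with sides $l_1,r_1$, vertices $x_0,x_1$ and punctures $x_2,\dots,x_{p+1}$. Let $c_j$ join $x_j$ to $x_{j+1}$, and let $l_j$ and $r_j$ join $x_j$ to $x_0$ on the two sides of this chain. The triangles give exactly the cycles above. For $m\ge3$, gluing a fan-triangulated $m$-gon along $r_1$ gives the remaining arrows.
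\end{proof}

\begin{lemma}\label{lem:link}
There is a symplectomorphism $X\to\R^4$ under which the exact fillings of $\lambda(m,p)$ correspond to the surfaces that satisfy all conditions for a filling in Definition~\ref{def:filling}, except possibly \textup{(G)}.
\end{lemma}

\begin{proof}
Use real coordinates $(\mathbf q,\mathbf p)$ on $X$. Let $V=\frac12\chi(|\mathbf q|)\mathbf q$, where $\chi$ vanishes near $0$, equals $1$ near infinity, and satisfies $0\le r\chi'(r)\le\frac12$. The Liouville field of $\theta_V=\theta-d\langle\mathbf p,V\rangle$ is $(V,\mathbf p-DV^{\mathsf T}\mathbf p)$. It points out of all large spheres, and this remains true as $\chi$ is deformed linearly to $1$. So $(X,\theta_V)$ is Liouville isomorphic to the standard $\R^4$. Throughout the deformation, the planes $\{\mathbf p=0\}$ and $\{\mathbf q=0\}$ are cones over a Legendrian link, which at the end is the standard Hopf link.

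After a diffeomorphism of the base, we may assume that $P$ is very close to $0$, and that $\eta_1=\pm\varepsilon|\mathbf q|^2\cos(\frac m2\arg\mathbf q)$ near infinity with $\varepsilon$ very small. The primitive $h-\langle\mathbf p,V\rangle$ of $\theta_V$ then vanishes on all ends. Hence our surfaces are the exact fillings of a Legendrian satellite of the Hopf link. The two patterns in $J^1S^1$ have the fronts $\pm\cos(m\phi/2)$ and $\langle x,e^{i\phi}\rangle$ for $x\in P$. These are the braid $\sigma_1^m$ and the full twist on $p$ strands.

Draw the Hopf link as the rainbow closure of $\sigma_1^2$, and form the satellite by taking vertically shifted copies of the front. At each cusp, one half twist of the pattern turns the shifted cusps into nested cusps by Reidemeister~II moves. What remains of the patterns is $\sigma_1^{m-2}$. The two crossings of the Hopf link become crossings of a block of $2$ strands with a block of $p$ strands. This is the rainbow closure of $\beta(m,p)$.
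\end{proof}

\subsection{Gradings}

We next show that (G) is automatic. A compact family of fillings can be pushed off a ray in $\R^4$, so we may regard fillings as lying in the symplectization of $\R^3$.

We use Seidel's isomorphism over a field of characteristic two; see \cite[Theorem~1.1, \S1.1.1 and \S1.3.2]{CDGG}, and also \cite[\S3]{GR} for local coefficients. Let $\epsilon$ be the augmentation of an exact filling $L$, and let $\epsilon_E$ be the augmentation twisted by a rank one local system $E$. Then the bilinearized contact cohomology of $(\epsilon_E,\epsilon)$ has the same total dimension as $H_*(L;E)$. This requires neither an orientation nor a grading. If $L$ has a Maslov potential, then $LCH^k_\epsilon\cong H_{1-k}(L)$ for the induced grading.

A rainbow closure has a \emph{standard} Maslov potential, equal to $0$ on the braid strands and to $1$ on the closing strands.

\begin{proposition}\label{prop:graded}
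Let $\lambda$ be the rainbow closure of a positive braid in which every generator occurs. Then every exact filling $L$ of $\lambda$ has an integer Maslov potential extending the standard one. In particular, $L$ is orientable.
\end{proposition}

\begin{proof}
After resolving the front \cite{Ng}, the Reeb chords are the crossings $a_i$, of standard degree $0$, and the right cusps $b_j$, of degree $1$. So $\partial a_i=0$, and no $b$ occurs in any $\partial b_j$.

The standard potential makes the Maslov class a relative class $\mu\in H^1(L,\lambda;\Z)$. Consider the local system $E=t^\mu$ over $\mathbb F_2(t)$, which is trivialized along $\lambda$. By the index formula, $\mu$ vanishes on the boundary of a rigid disk whose only puncture is at some $a_i$. Thus $\epsilon_E(a_i)=\epsilon(a_i)$, and the bilinearized complexes of $(\epsilon_E,\epsilon)$ and $(\epsilon,\epsilon)$ coincide. Hence $\dim H_*(L;E)=\dim H_*(L)$. By \cite{Gro}, $L$ has no closed components, so
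\[
\dim H_*(L;E)=2\dim H_0(L;E)-\chi(L).
\]
It follows that $E$ is trivial on every component. So the absolute Maslov class vanishes.

Choose a Maslov potential on $L$. On each component of $\lambda$ it differs from the standard one by an integer, which we call the level. Suppose that the levels are not all equal. Since the diagram is connected, two components of different levels cross. Each of them passes over the other, so some chord $a$ between them has negative degree in the new grading.

Chords joining different levels have nonzero degree, so $\epsilon$ vanishes on them. Since $b_j$ starts and ends on one component, no word in $\partial b_j$ contains exactly one such chord. Hence $a$ does not occur in the linearized differential, and it gives a nonzero class of negative degree. This contradicts $LCH^k_\epsilon\cong H_{1-k}(L)$. So all levels are equal, and we may shift them to zero.
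\end{proof}

\subsection{Lagrangian fillings and seeds}

Let $\chart(L)$ be the toric chart of $L$ in the augmentation variety. It is a Hamiltonian isotopy invariant, and distinct seeds have distinct charts; see \cite[\S1]{CG}.

\begin{theorem}[{Casals--Gao \cite[Theorem~1.1 and \S1]{CG}}]\label{thm:CG}
The rainbow closure of a positive braid has an exact filling $L_0$ with the following property. For every sequence of seeds $\Sigma_0,\dots,\Sigma_r$ obtained by mutations from the initial seed, there are exact fillings $L_1,\dots,L_r$ such that, for each $i$:
\begin{enumerate}
\item $\chart(L_i)$ is the chart of $\Sigma_i$;
\item $L_i$ has an attached Lagrangian disk for each mutable vertex of $\Sigma_i$, and the intersection matrix of the boundaries of these disks is the exchange matrix of $\Sigma_i$;
\item surgery along each disk gives the chart of the corresponding mutation of $\Sigma_i$, and for $i<r$ the filling $L_{i+1}$ is obtained by one of these surgeries.
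\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:links}
Every exact filling of $\lambda(m,p)$ is orientable, has Maslov class zero, and induces a cluster chart. The map $\chart$ is a bijection from Hamiltonian isotopy classes of exact fillings to seeds, and every class is weakly contractible. In particular, this holds for $\lambda(\exD_n)$ for all $n\ge4$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:surfaces} and Lemma~\ref{lem:link}, some exact filling satisfies (G). By Proposition~\ref{prop:graded} and its proof, all Maslov potentials on exact fillings induce the same potential on the link, up to a common shift. Hence all exact fillings satisfy (G). So the space of exact fillings is $\Fill(S)$. By Theorem~\ref{thm:surfaces}, its components are weakly contractible, and we identify them with the vertices of $\Ex(S)$.

It remains to compare this identification with $\chart$. By Lemma~\ref{lem:quiver} and Theorem~\ref{thm:FST}, the exchange graph of $\beta(m,p)$ is isomorphic to $\Ex(S)$, compatibly with exchange matrices. Both graphs are regular of degree $d=m+3p-3$.

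Call a vertex of $\Ex(S)$ \emph{reached} if it is the class of some $L_r$ in Theorem~\ref{thm:CG}. The $d$ surgeries of $L_r$ have charts that differ from each other and from $\chart(L_r)$. By Proposition~\ref{prop:flip}, they are exactly the $d$ neighbors of $[L_r]$.

Each of these neighbors is reached. To see this, apply Theorem~\ref{thm:CG} to the sequence extended by the corresponding mutation, and call the fillings $L_i'$. Since the neighbors of a reached vertex have distinct charts, induction gives $[L_i']=[L_i]$ for $i\le r$. So $[L'_{r+1}]$ is the given neighbor. As $\Ex(S)$ is connected, every vertex is reached.

Thus every exact filling has a cluster chart, and $\chart$ is a covering map from $\Ex(S)$ to the exchange graph. By Proposition~\ref{prop:flip}, formula \eqref{eq:intersection} and Theorem~\ref{thm:CG}(2), this covering preserves the numbers $|b_{ef}|$. It is an isomorphism by Lemma~\ref{lem:cover}.
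\end{proof}

\end{document}
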